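\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\varnothing}
\newcommand{\s}[1]{\mathsf{#1}}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Rational growth among automatic groups]{RATIONAL GROWTH IS NOT A GROUP INVARIANT \\ AMONG AUTOMATIC GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The \emph{growth series} of a group with finite generating set $\cA$ records the sizes of the balls in the word metric, and the \emph{translation number} of an element $g$ is the limit of $|g^n|_{\cA}/n$. In a hyperbolic group both are rational for every $\cA$. We show that neither need be rational in a biautomatic group. The right-angled Artin group $F_2\times F_2\times\Z$, and the braid group on any prime number $p\geq 5$ of strands, have finite generating sets whose growth series are not even D-finite. Every positive real number that is computable in polynomial time is a translation number in $F_2\times F_2\times\Z$ for some finite generating set.

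\medskip

\noindent Keywords: growth series, translation number, automatic group, braid group.
\end{abstract}

\maketitle

\section{Introduction}

Let $\cA$ be a finite generating set for a group $G$. Write $|g|_{\cA}$ for the word length of $g\in G$, and $\gamma_{\cA}(n)$ for the number of elements of length at most $n$. The \emph{growth series} of $(G,\cA)$ is $\sum_{n\geq 0}\gamma_{\cA}(n)t^n$, and the \emph{translation number} of $g$ is $\lim_{n\to\infty}|g^n|_{\cA}/n$.

Both change with $\cA$. In $\Z=\langle a\rangle$, for instance, $a$ has translation number $1$ with respect to $\{a\}$ and $1/3$ with respect to $\{a^2,a^3\}$. Our concern is whether a change of generators can destroy their rationality.

The growth series is a rational function for every finite generating set when $G$ is hyperbolic \cite{Cannon,Gromov}, virtually abelian \cite{Benson}, or the three-dimensional Heisenberg group \cite{DS}. On the other hand, Stoll \cite{Stoll} found that the five-dimensional Heisenberg group has a rational series for one generating set and a transcendental series for another. It is a long-standing problem to decide which groups have rational growth for all generating sets; see \cite{DS,GH}. Automatic groups are the natural test case. They include the hyperbolic and the virtually abelian groups, they exclude Stoll's example \cite{ECHLPT}, and familiar ones such as right-angled Artin groups \cite{Chiswell} and braid groups \cite{Charney} have rational growth for suitable generators. To our knowledge it has remained open whether an automatic group can have an irrational growth series. We show that it can.

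A power series is \emph{D-finite} if it satisfies a non-trivial linear differential equation with polynomial coefficients. All rational and algebraic series are D-finite.

\begin{theorem}\label{growth}
The group $F_2\times F_2\times\Z$ has growth series
\[
\frac{(1+t)^3}{(1-t)^2(1-3t)^2}
\]
with respect to its five standard generators, but it has a finite generating set $\cB$ whose growth series is not D-finite. For all large $n$, the number $\gamma_{\cB}(n)$ is divisible by $3$ if and only if $n$ is not in
\[
\cH \ = \ \{\,3r^2+3r+1 \mid r=1,2,\ldots\,\}.
\]
\end{theorem}

Translation numbers raise a parallel question. Gersten \& Short \cite{GS} made them a basic tool in the study of biautomatic groups. They are rational in hyperbolic groups for every finite generating set \cite{Gromov,Swenson}. For particular generating sets they are also rational in certain small cancellation groups \cite{Kapovich} and in Garside groups \cite{LL}. Conner \cite{Conner} produced finitely generated groups with irrational translation numbers, but we know of no earlier biautomatic example.

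Call a real number $\tau$ \emph{polynomial-time computable} if a rational number within $2^{-n}$ of $\tau$ can be computed in time polynomial in $n$. Examples are $e$, $\pi$ and all real algebraic numbers.

\begin{theorem}\label{translation}
For every polynomial-time computable $\tau>0$ there are a finite generating set $\cC$ for $F_2\times F_2\times\Z$ and an element whose translation number with respect to $\cC$ is $\tau$.
\end{theorem}

We will derive Theorem~\ref{growth} from a criterion that also covers braid groups:

\begin{theorem}\label{braid}
For every prime $p\geq 5$, the braid group $B_p$ has a finite generating set whose growth series is not D-finite.
\end{theorem}

Our starting point is the proof by Riley \& Warshall \cite{RW} that unbounded dead-end depth is not a group invariant. Their group $H$ is the product of the lamplighter group with a central $\Z$. They choose generating sets that ignore this splitting and that bundle each step of the lamplighter with the switching of lamps. Switching is then free, and word length can be read from the distance travelled. We do the same with travel along a central $\Z$, and with the operations of a two-stack machine in place of the switches. A word can travel at nearly full speed only if the operations it carries form a correct computation.

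Other ingredients also have precedents. Encoding computations in a product of free groups goes back to Mihailova \cite{Mihailova}. Garrabrant \& Pak \cite{GP} combined two-stack automata with congruences to show that the number of \emph{words} representing the identity in such a product need not have a D-finite generating function, and Lemma~\ref{sparse} below is a variant of one of their arguments. The spacer letter in Section~\ref{model} adapts a device of Corson \cite{Corson} and Kambites \cite{Kambites}, and the counting function in Section~\ref{proof2} is of the type introduced by Brooks \cite{Brooks}. What has to be added is control of geodesics, and a way of counting \emph{elements} when most of the ball is unknown. For the latter we use an automorphism of prime order that fixes only a cyclic subgroup.

The machine model is set up in Section~\ref{model} and used to prove Theorem~\ref{growth} in Section~\ref{proof1}. Section~\ref{odometer} builds the machine needed for Theorem~\ref{translation}, whose proof occupies Section~\ref{proof2}. The short Section~\ref{braids} deals with braid groups.

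\section{A two-stack model for a product of free groups}\label{model}

A \emph{machine} consists of a finite alphabet $\Sigma$ and finitely many \emph{rules}
\[
(x_1,x_2)\to(w_1,w_2),
\]
where $x_1,x_2\in\Sigma$ and $w_1,w_2$ are words over $\Sigma$, possibly empty. A \emph{configuration} is a pair of words over $\Sigma$, which we picture as stacks with their tops on the right. The rule above applies to any configuration $(u_1x_1,u_2x_2)$ and turns it into $(u_1w_1,u_2w_2)$. We say that it \emph{pops} $x_1,x_2$ and \emph{pushes} the letters of $w_1,w_2$. A sequence of rules is a \emph{run} if there is some configuration to which they can be applied in succession. Any consecutive part of a run is again a run.

Let $\Phi$ be the free group on $\Sigma\cup\{h\}$, where $h$ is a new letter, the \emph{spacer}. A \emph{spaced form} of a word $w=y_1\cdots y_r$ over $\Sigma$ is an element $h^{k_1}y_1\cdots h^{k_r}y_r$ with all $k_i\geq 1$. We write $\wh w=hy_1\cdots hy_r$. The \emph{moves} are the following elements of $\Phi\times\Phi$:
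\begin{itemize}
\item $(x_1^{-1}\wh w_1,\ x_2^{-1}\wh w_2)$, for each rule $(x_1,x_2)\to(w_1,w_2)$, and
\item the two \emph{sweeps} $(h^{-1},1)$ and $(1,h^{-1})$.
\end{itemize}
We identify a rule with its move.

\begin{lemma}\label{simulate}
Suppose a run takes $(u_1,u_2)$ to $(v_1,v_2)$. Sweeps can be inserted among its rules so that right multiplication by the resulting moves takes $(\wh u_1,\wh u_2)$ to a pair of spaced forms of $v_1$ and $v_2$.
\end{lemma}

\begin{proof}
Suppose the current elements are spaced forms of the current stacks, and the next rule is $(x_1,x_2)\to(w_1,w_2)$. The $i$-th element ends in $hx_i$. If $w_i$ is non-empty, multiplying by $x_i^{-1}\wh w_i$ gives a spaced form of the new stack. Otherwise it gives such a form followed by a positive power of $h$, which we remove with sweeps.
\end{proof}

In a group, nothing prevents us from popping a letter that is not there. The spacers ensure that doing so leaves a trace. In a reduced word, a \emph{peak} is a positive letter followed by a negative one, and a \emph{valley} is a negative letter followed by a positive one.

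\begin{lemma}\label{permanent}
Start with $\wh u$ and multiply on the right by the $i$-th coordinates of a sequence of moves, one letter at a time, reducing at each step. Then no positive letter cancels on arrival. So a negative letter that does not cancel on arrival stays for good, as does everything to its left. Every valley has the form $x^{-1}h$ with $x\in\Sigma$, and each move creates at most one.
\end{lemma}

\begin{proof}
We check by induction that, after each move, every positive letter from $\Sigma$ is immediately preceded by $h$. This is true of $\wh u$. Multiplying by $h^{-1}$ either appends $h^{-1}$ or deletes a final $h$, and so preserves the property. Multiplying by $x^{-1}$ either deletes a final $x$, exposing an $h$, or appends $x^{-1}$. In neither case does the result end in $h^{-1}$. As $\wh w$ is empty or begins with $h$, it is then appended without cancellation and the property persists. A valley is created only when $\wh w$ lands on $x^{-1}$.
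\end{proof}

\begin{lemma}\label{exact}
There are $n$ moves whose product is $(\wh u_1,\wh u_2)^{-1}$ if and only if $n=3T$ and some run of $T$ rules takes $(u_1,u_2)$ to $(\e,\e)$. In particular, no non-empty product of moves is trivial.
\end{lemma}

\begin{proof}
Suppose multiplying $(\wh u_1,\wh u_2)$ by $n$ moves, $T$ of which are rules, gives the identity. By Lemma~\ref{permanent} every negative letter cancels on arrival. Ignoring spacers, we see that the rules form a run from $(u_1,u_2)$ to $(\e,\e)$. This run pops $2T$ letters, so the letters initially present or later pushed number $2T$. Each came with one spacer, and so there are $2T$ sweeps and $n=3T$. The converse follows from Lemma~\ref{simulate} and the same count. The last claim is the case $u_1=u_2=\e$.
\end{proof}

For Theorem~\ref{translation} we will need a version that tolerates errors.

\begin{lemma}\label{robust}
Suppose the product of a sequence of moves is $(W_1,W_2)$, where $W_1$ and $W_2$ are reduced words with $v$ valleys between them. Then the rules in the sequence can be cut into at most $v+3$ consecutive runs.
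\end{lemma}

\begin{proof}
Build $W_i$ from the empty word as in Lemma~\ref{permanent}, and call the longest positive suffix of the current word its \emph{tail}. Say a move is \emph{faulty} in coordinate $i$ if its negative letter fails to cancel and lands on a non-empty tail. This creates a peak that survives in $W_i$. Peaks and valleys alternate, so there are at most $v+2$ faults in the two coordinates together.

Cut the sequence just before each move that is faulty in coordinate $i$, and consider one of the pieces. Either the piece starts from the empty word, or its first letter empties the tail. From then on the tail consists of letters supplied by this piece. Let $x_1^{-1},\ldots,x_s^{-1}$, in order, be the inverses of letters of $\Sigma$ that arrive during the piece and do not cancel. Except in the first move, each arrives when the tail is empty.

Now operate on the stack $x_s\cdots x_1$ according to the $i$-th coordinates of the rules in the piece. By induction, after each move the stack is $x_s\cdots x_{r+1}$ followed by the $\Sigma$-letters of the tail, where $x_1^{-1},\ldots,x_r^{-1}$ have arrived so far. So every rule finds the letter it needs on top. Cutting at the faults of both coordinates therefore gives at most $v+3$ pieces, and the rules in each form a run.
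\end{proof}

\section{Proof of Theorem~\ref{growth}}\label{proof1}

The series for the standard generators is obtained by multiplying the series that count spheres in the three factors and dividing by $1-t$.

To construct $\cB$ we use the machine with alphabet $\{\s R,\s L,\s S,\s c,\s e,\s y\}$ and rules
\[
\begin{array}{lll}
(\s R,\s c)\to(\s{cR},\e), \quad & (\s R,\s e)\to(\e,\s{eL}), \quad & (\s c,\s L)\to(\e,\s{cL}),\\
(\s e,\s L)\to(\s{eR},\s c), & (\s R,\s e)\to(\e,\s S), & (\s c,\s S)\to(\e,\s S),\\
(\s e,\s S)\to(\e,\e), & (\s y,\s y)\to(\s y,\s y), & (\s y,\s y)\to(\e,\e).
\end{array}
\]
From $(\s{eR},\s{ec}^i)$ the machine is forced to $(\s{ec}^i\s R,\s e)$, where it has two choices. One leads to $(\s{eR},\s{ec}^{i+1})$ and the other to $(\e,\e)$, in both cases after $2i+2$ rules in all. So the runs from $(\s{eR},\s e)$ to $(\e,\e)$ have lengths
\[
\sum_{i=0}^{r-1}(2i+2) \ = \ r(r+1), \qquad r=1,2,\ldots.
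\]
The runs from $(\s y,\s y)$ to $(\e,\e)$ have all positive lengths.

\begin{proposition}\label{criterion}
Let $G$ be a finitely generated group, $p$ an odd prime, $\theta$ an automorphism of $G$ with $\theta^p=1$, and $\pi:G\to\Z$ a homomorphism with $\pi\theta=\pi$. Suppose that
\begin{enumerate}
\item[(i)] the fixed subgroup of $\theta$ is $\langle d\rangle$, where $\pi(d)>0$ and $z=d^k$ is central for some $k\geq 1$, and
\item[(ii)] there are a subgroup $A\cong F_2\times F_2$ of $\ker\pi$ and a homomorphism $f$ from $\langle A,\theta A,\ldots,\theta^{p-1}A\rangle$ to $A$ with $f(\theta^i(x))=x$ for all $x\in A$ and all $i$.
\end{enumerate}
Then $G$ has a finite generating set $\cB$ such that, for all large $n$,
\[
\gamma_{\cB}(n)-1+4k \ \equiv \
\begin{cases} 2 & \text{if } n\in\cH,\\ 0 & \text{otherwise}\end{cases}
\pmod p .
\]
\end{proposition}

\begin{proof}
Embed $\Phi\times\Phi$ in $A$, and define the \emph{height} of $g\in G$ to be $\pi(g)/\pi(z)$. Take a finite generating set $\cA$ for $G$ that contains $d$. Choose a multiple $K\geq 4$ of $p$ such that all elements of $\cA^{\pm1}$ have height at most $K-2$. Let $\cB$ be the union of the $\theta$-orbits of
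\begin{enumerate}
\item[(1)] $z^K M$, for every move $M$,
\item[(2)] $z^{K-1}(h\s e\,h\s R,\ h\s e)$,
\item[(3)] $d^j(h^i\s y,\ h\s y)$, for $1\leq i\leq 3$ and $-2k<j\leq k(K-2)$, and
\item[(4)] the elements of $\cA$.
\end{enumerate}
Generators in the orbits of type (1) have height $K$ and those of type (2) have height $K-1$. Every other element of $\cB^{\pm1}$ has height at most $K-2$.

We claim that, for $n\geq 3kK$ and $m\geq 0$, we have $|d^m|_{\cB}\leq n$ if and only if either
\[
m\leq k(Kn-2), \qquad\text{or}\qquad m=k(Kn-1)\text{ and } n\in\cH.
\]

Suppose first that $m\leq k(Kn-2)$. If $m\leq 3kK-2k$ then $|d^m|_{\cB}\leq m\leq n$. Otherwise we can write $m=j+kK(n'-1)$ with $4\leq n'\leq n$ and $-2k<j\leq k(K-2)$. Write $n'-1=3T+(i-1)$ with $T\geq 1$ and $1\leq i\leq 3$. By Lemma~\ref{exact} there are $3T$ moves that take $(h\s y,h\s y)$ to the identity. These, followed by $i-1$ sweeps, take $(h^i\s y,h\s y)$ to the identity. So $d^m$ is the product of one generator of type (3) and $n'-1$ of type (1).

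Suppose next that $m>k(Kn-2)$ and that a word of length at most $n$ represents $d^m$. Its height exceeds $Kn-2$. So it has exactly $n$ letters, all of type (1) except possibly for one of type (2). As $z$ is central, the word equals $z^{Kn}x$ or $z^{Kn-1}x$ accordingly, where $x$ is a product of $\theta$-translates of elements of $A$. Then $x\in\langle d\rangle\cap\ker\pi$, so $x=1$ and $f(x)=1$.

In the first case $f(x)$ is a product of $n$ moves, contrary to Lemma~\ref{exact}. In the second case $m=k(Kn-1)$, and after a cyclic permutation $f(x)$ becomes $(h\s e\,h\s R,\,h\s e)$ followed by $n-1$ moves. Lemma~\ref{exact} then gives $n-1=3r(r+1)$ for some $r\geq1$, that is, $n\in\cH$. Conversely, when $n\in\cH$ the same lemma supplies a word of length $n$ for $z^{Kn-1}$. This proves the claim.

Since $\theta$ preserves $\cB$, it permutes the ball of radius $n$ about the identity. Its orbits have size $p$, apart from the fixed points, which are the powers of $d$. By the claim the ball contains $2k(Kn-2)+1$ of these, and two more when $n\in\cH$. As $p$ divides $K$, the result follows.
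\end{proof}

\begin{lemma}\label{sparse}
Let $p$ be an odd prime. Suppose $(s_n)$ is a sequence of integers such that, for large $n$, we have $p\nmid s_n$ exactly when $n\in\cH$. Then $\sum s_nt^n$ is not D-finite.
\end{lemma}

\begin{proof}
The coefficients of a D-finite series satisfy a non-trivial linear recurrence with polynomial coefficients, and so does their restriction to any arithmetic progression \cite[\S6.4]{Stanley}. So if our series were D-finite, then $s'_u=s_{3pu+1}$ would satisfy
\begin{equation}\label{recurrence}
P_0(u)s'_u+\cdots+P_l(u)s'_{u+l} \ = \ 0
\end{equation}
for all large $u$, with polynomials $P_i$ not all zero. As the $s'_u$ are integers, we may take $P_i\in\Z[u]$.

For large $u$ we have $p\nmid s'_u$ exactly when $pu=r(r+1)$ for some $r\geq 1$, that is, when $u$ lies in
\[
U=\{\,pr^2+r \mid r\in\Z,\ r\neq 0\,\}.
\]
The gaps in $U$ tend to infinity. Also $U$ meets every residue class modulo every power of $p$ infinitely often, because the identity
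\[
(pr^2+r)-(pr'^2+r')=(r-r')\bigl(p(r+r')+1\bigr)
\]
shows that $r\mapsto pr^2+r$ permutes these classes.

Choose an integer $u_0$ at which the $P_i$ do not all vanish. Let $p^v$ be the largest power of $p$ dividing every $P_i(u_0)$, and choose $i_0$ with $p^{v+1}\nmid P_{i_0}(u_0)$. There are arbitrarily large $u\equiv u_0 \pmod{p^{v+1}}$ for which $u+i_0$ is the only element of $U$ among $u,\ldots,u+l$. For such $u$, exactly one term of (\ref{recurrence}) is not divisible by $p^{v+1}$. This is a contradiction.
\end{proof}

It remains to check that Proposition~\ref{criterion} applies to $F_2\times F_2\times\Z$ with $p=3$ and $k=1$. Consider the free product $\langle\sigma\rangle\ast\langle\rho\rangle$ of two groups of order $3$. Let $F$ be the kernel of the homomorphism to $\Z/3\Z$ that sends both $\sigma$ and $\rho$ to $1$. Then $F$ acts freely on the Bass--Serre tree, and the quotient has two vertices and three edges, so $F\cong F_2$. The centraliser of $\sigma$ in the free product is $\langle\sigma\rangle$, so conjugation by $\sigma$ fixes no non-trivial element of $F$. Take $G=F\times F\times\langle z\rangle$, let $\theta$ conjugate the first two coordinates by $\sigma$, and let $\pi$ be the exponent of $z$. Then (i) holds with $d=z$.

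The subgroups $\rho^i\langle\sigma\rangle\rho^{-i}$, for $i=0,1,2$, generate their free product. So if $J$ is generated by the last two of them, then $\langle\sigma,J\rangle=\langle\sigma\rangle\ast J$. Hence $J$, $\sigma J\sigma^{-1}$ and $\sigma^2J\sigma^{-2}$ generate their free product, and the same is true of the three conjugates of $E=J\cap F$. The argument used for $F$ shows that $E\cong F_2$. So (ii) holds for $A=E\times E$, where $f$ identifies the three free factors with $E$ in each coordinate.

Proposition~\ref{criterion} now gives the congruence in Theorem~\ref{growth}, since $-1+4k=3$. By Lemma~\ref{sparse} the growth series is not D-finite. \qed

\section{An odometer model for a real number}\label{odometer}

We next build a machine that pays out at a prescribed average rate. It is essential that the machine cannot be made to overpay by starting it in a corrupted configuration.

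\begin{proposition}\label{machine}
Let $\tau>0$ be polynomial-time computable. There is a constant $C$ with the following property. Given an integer $D\geq 2$, put
\[
j=\lceil D\tau\rceil+1 \qquad\text{and}\qquad \mu=j-D\tau\in[1,2).
\]
Then there is a machine with distinguished letters $\s m,\s q,\s o$ and distinguished rules, called \emph{ticks}, each carrying a \emph{value} in $\{0,\ldots,6\}$, such that the following hold.
\begin{enumerate}
\item[(i)] Every tick replaces $\s m$ by $\s{mmq}$ on the first stack, and $\s m$ occurs nowhere else in the rules.
\item[(ii)] In every run with $T$ ticks, their values sum to at most $\mu T+18$.
\item[(iii)] If $1\leq N<2^\ell$, then some run takes $(\s{mq},\s o^\ell)$ to $(\s m^{N+1}\s q,w)$, where $w$ has length $\ell$. This run has $N$ ticks, and their values sum to within $12$ of $\mu N$. The number of its rules plus the number of letters they push is at most $C(\log_2D)^CN$.
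\end{enumerate}
\end{proposition}

\begin{proof}
Fix an algorithm that approximates $\tau$. From it, and the binary expansions of $D$ and $j$, we can compute for each $i\geq 1$ an integer $A_i$ with $|4^i\mu-A_i|\leq 1$. The time required is bounded by a polynomial in $i+\log_2D$ that depends only on $\tau$. Put $A_0=2$ and $c_i=A_i-4A_{i-1}+6$. Then $1\leq c_i\leq 11$, and by telescoping
\[
\mu \ = \ \sum_{i\geq 1}c_i4^{-i}.
\]

Our machine will be a deterministic one-tape Turing machine, written in the usual two-stack form. The alphabet is divided into \emph{states} and \emph{tape symbols}. The stacks hold the parts of the tape to the left and right of the head. A state sits on top of one stack and scans the top of the other. Each rule pops one state and one tape symbol, and pushes at most three letters, exactly one of which is a state; that state is left on top of its stack. Such rules can rewrite the scanned symbol, pass over it or turn back, and insert or delete cells. Note that every rule of a run, after the first, must pop the state just pushed. So a run follows the program, whatever lies deeper in the stacks.

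Among the tape symbols are the four \emph{cells} $(e,f)\in\{0,1\}^2$, and $\s o=(0,0)$. The machine is \emph{at rest} when the first stack ends in $\s{mq}$. In that situation let $(e_1,f_1),(e_2,f_2),\ldots$ be the longest string of cells at the top of the second stack, read downwards. They represent a \emph{counter} $\sum e_i2^{i-1}$ and a \emph{fraction} $\sum f_i2^{-i}\in[0,1)$. From rest the machine performs a \emph{round}, as follows.
\begin{enumerate}
\item It inserts a marker to the left of the first cell and adds $1$ to the counter. That is, it finds the least $i$ with $e_i=0$, sets $e_i=1$, and clears $e_1,\ldots,e_{i-1}$. We call $i$ the \emph{depth} of the round. If it meets something other than a cell first, then no rule applies.
\item It computes $c_i$ in newly inserted workspace. The numbers $D$ and $j$ are built into the program.
\item It adds $c_i2^{-i}$ to the fraction, which affects only $f_1,\ldots,f_i$. It keeps the fractional part, and remembers the integer part $V\leq 6$ in its state.
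\item It returns to the left, deleting the workspace and the marker, and applies a rule $(\s m,\s q_V)\to(\s{mmq},\e)$. This is a tick, and its value is $V$.
\end{enumerate}
A round reads only the first $i$ cells, the symbols it has itself inserted, and the top $\s m$. It ends at rest, and its length is bounded by a polynomial in $i+\log_2D$ that depends only on $\tau$. Property (i) is clear.

Consider $T$ consecutive complete rounds, starting from any configuration at rest. A round has depth $i$ exactly when the new value of the counter is congruent to $2^{i-1}$ modulo $2^i$. So the number of rounds of depth $i$ differs from $2^{-i}T$ by at most $1$. The total amount added to the fraction therefore differs from $\sum c_i4^{-i}T=\mu T$ by at most $\sum c_i2^{-i}\leq 11$. The sum of the values differs from this total by less than $1$, and hence from $\mu T$ by at most $12$.

In an arbitrary run the first tick has value at most $6$ and leaves the machine at rest, and each later tick completes a round. This gives (ii). For (iii), perform $N$ rounds from $(\s{mq},\s o^\ell)$. The counter does not overflow, and at most $2^{1-i}N$ of the rounds have depth $i$. Summing over $i$ gives the bound on the numbers of rules and pushed letters.
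\end{proof}

\section{Proof of Theorem~\ref{translation}}\label{proof2}

Put $K_0=C(\log_2D)^C$ and $K=\lfloor K_0/\tau\rfloor+1$. As $C$ does not depend on $D$, we can fix $D$ so large that
\begin{equation}\label{largeD}
D \ \geq \ 38K+271.
\end{equation}
Take $j$, $\mu$ and the machine from Proposition~\ref{machine}, and list its alphabet as $y_1,\ldots,y_s$ with $y_s=\s m$. Define a homomorphism $\kappa$ from $\Phi$ to $F_2=\langle a,b\rangle$ by
\[
\kappa(h)=ba,\qquad \kappa(y_i)=a^ib^i\ \ (i<s),\qquad \kappa(\s m)=a^{s+1}b^s,
\]
and apply it coordinatewise to $\Phi\times\Phi$.

Let $G=F_2\times F_2\times\langle z\rangle$. The \emph{principal} generators are the elements
\[
\kappa(M_1\cdots M_r)\,z^{D+V},
\]
where $M_1,\ldots,M_r$ is any sequence of $r\leq K$ moves, possibly empty, and $V$ is the sum of the values of the ticks among them. Let $\cC$ consist of these and the five standard generators. We will show that
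\[
g \ = \ (\kappa(h^2\s m),\,1,\,z^j)
\]
has translation number $\tau$.

\begin{lemma}\label{upper}
$|g^N|_{\cC}\leq\tau N+O(\log N)$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil\log_2(N+1)\rceil$. Use $O(\log N)$ standard generators to write the image under $\kappa$ of $(h\s m\,h\s q,\,(h\s o)^\ell)$. Follow this with the run of Proposition~\ref{machine}(iii), with sweeps inserted as in Lemma~\ref{simulate}. Each tick replaces the topmost $h\s m$ in the first coordinate by $h^2\s m\,h\s m\,h\s q$. So we reach the image of
\[
\bigl((h^2\s m)^N\,h\s m\,h\s q,\ w'\bigr),
\]
where $w'$ is a spaced form of a word of length $\ell$. Remove $h\s m\,h\s q$ and the $\ell$ letters of $w'$ from $\Sigma$ using $O(\log N)$ standard generators, and remove the spacers of $w'$ using sweeps.

Each sweep deletes the spacer belonging to one letter that was initially present or was pushed. So we have used at most $K_0N+\ell+2$ moves, in at most $\ell+1$ uninterrupted blocks. They can be bundled into $K_0N/K+O(\log N)$ principal generators. As $K_0/K<\tau$, for large $N$ we can add copies of the principal generator $z^D$ to make the number of principal generators exactly $\lfloor\tau N\rfloor$. The exponent of $z$ is then within $D+12$ of $D\tau N+\mu N=jN$, and a bounded number of letters $z^{\pm1}$ corrects it.
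\end{proof}

A geodesic is free to interrupt the machine and tamper with its stacks. To bound what this can gain, we count valleys. For a reduced word $w$ in $F_2$, let $\psi(w)$ be the number of occurrences of $a^{-1}b$ minus the number of occurrences of $b^{-1}a$. Then $\psi(w^{-1})=-\psi(w)$. If $w=uv$ and $w'=v^{-1}u'$ are reduced words with $uu'$ reduced, then the contributions of $v$ and $v^{-1}$ cancel, and only three junctions remain. So
\[
|\psi(ww')-\psi(w)-\psi(w')| \ \leq \ 3.
\]
Define $\Psi(w_1,w_2,z^i)=\psi(w_1)+\psi(w_2)$. This function on $G$ satisfies the same inequality with $6$ in place of $3$.

\begin{lemma}\label{count}
If $(W_1,W_2)$ is a product of moves, written as a pair of reduced words, then $\psi(\kappa(W_i))$ is the number of valleys in $W_i$.
\end{lemma}

\begin{proof}
Replace each letter of $W_i$ by its image. By Lemma~\ref{permanent} each valley has the form $x^{-1}h$ with $x\in\Sigma$. As $\kappa(x)$ begins with $a$ and $\kappa(h)$ with $b$, nothing cancels there and we obtain a valley $a^{-1}b$. None of the words $\kappa(h),\kappa(y_1),\ldots,\kappa(y_s)$ is a suffix of another, so cancellation at a peak leaves part of each of the two words that meet there. Hence reduction neither creates nor destroys a valley.
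\end{proof}

\begin{lemma}\label{lower}
$|g^N|_{\cC}\geq\tau N-54/D$.
\end{lemma}

\begin{proof}
Take a word of length $n$ on $\cC^{\pm1}$ that represents $g^N$. Suppose $n-\nu$ of its letters are principal generators, and fix a defining sequence of moves for each of them. The other $\nu$ letters are inverses of principal generators or standard generators and their inverses. They separate $\nu+1$ \emph{stretches} of principal generators, some possibly empty. Let $T$ be the number of ticks in these stretches and $V$ the sum of their values.

Let $v$ be the total number of valleys in the products of the moves of the individual stretches. By Lemma~\ref{count} the values of $\Psi$ on the stretches sum to $v$. By Lemmas~\ref{permanent} and~\ref{count}, each of the other $\nu$ letters has $\Psi\geq-2K$. The free coordinates of $g^N$ are positive words, so $\Psi(g^N)=0$. As $g^N$ is a product of these $2\nu+1$ factors,
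\[
0 \ \geq \ v-2K\nu-12\nu.
\]
Applying Lemma~\ref{robust} to each stretch, we find that the rules in the stretches can be cut into at most $v+3(\nu+1)\leq(2K+15)\nu+3$ runs. So Proposition~\ref{machine}(ii) gives
\[
V \ \leq \ \mu T+(36K+270)\nu+54.
\]

Next let $\chi:G\to\Z$ be the exponent sum of $a$ minus that of $b$ in the first coordinate. The only letter of $\Sigma\cup\{h\}$ whose image contributes to $\chi$ is $\s m$, which contributes $1$. So $\chi(g^N)=N$. By Proposition~\ref{machine}(i) the stretches contribute $T$, and each of the other letters contributes at least $-K$. Thus $T\leq N+K\nu$. As $\mu<2$, we get
\[
V \ \leq \ \mu N+(38K+270)\nu+54.
\]

Finally, comparing exponents of $z$ gives $jN\leq D(n-\nu)+V+\nu$. Therefore, by (\ref{largeD}),
\[
D\tau N \ = \ (j-\mu)N \ \leq \ D(n-\nu)+(38K+271)\nu+54 \ \leq \ Dn+54. \qedhere
\]
\end{proof}

Together, Lemmas~\ref{upper} and~\ref{lower} show that $|g^N|_{\cC}/N\to\tau$. \qed

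\medskip

Theorem~\ref{translation} extends to every finitely generated group that retracts onto $F_2\times F_2\times\Z$. Indeed, $\cC$ can be enlarged to a generating set by adding finitely many elements of the kernel, and this does not change lengths in the retract. So it holds for every right-angled Artin group whose defining graph contains an induced cone over a square.

\section{Growth in braid groups}\label{braids}

Here we prove Theorem~\ref{braid}. By Lemma~\ref{sparse}, applied to $\gamma_{\cB}(n)-1+4k$, it is enough to verify the hypotheses of Proposition~\ref{criterion}.

Let $\pi$ be the exponent sum in the Artin generators $\sigma_1,\ldots,\sigma_{p-1}$, and let $\theta$ be conjugation by $d=\sigma_1\cdots\sigma_{p-1}$. The element $d^p$ is central, and the centraliser of $d$ is $\langle d\rangle$; see \cite{BDM} or \cite[\S3]{GW}. So (i) holds with $k=p$.

For (ii), regard $B_p$ as the mapping class group of a disc with $p$ punctures. Capping the boundary maps it to the mapping class group of a sphere $X$ with $p+1\geq 6$ punctures. A curve in $X$ that separates three punctures from the others has a pair of intersecting curves on each side. Let $\Gamma$ be the set of these four curves.

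We use standard facts about measured foliations \cite{FLP}. The attracting foliations of pseudo-Anosov maps are dense in the space of projective measured foliations on $X$, and $d$ acts non-trivially on that space. So some pseudo-Anosov $\phi$ has an attracting foliation $\lambda$ whose projective class is not fixed by $d$. As $p$ is prime, it is not fixed by $d^i$ for any $0<i<p$. Since $\lambda$ is filling and uniquely ergodic, it has positive intersection number with each of these $d^i\lambda$. For every curve $\alpha$, the curves $\phi^n(\alpha)$ converge projectively to $\lambda$, and intersection number is continuous. So, after replacing $\Gamma$ by $\phi^n(\Gamma)$ for a large $n$, every curve of $d^i\Gamma$ intersects every curve of $d^{i'}\Gamma$ whenever $i\not\equiv i'\pmod p$.

Koberda \cite[Theorem~1.1]{Koberda} proved that, given finitely many distinct essential curves, all sufficiently high powers of the Dehn twists about them generate a right-angled Artin group, in which two generators commute exactly when their curves are disjoint. For our $4p$ curves in $X$ this group is a free product of $p$ copies of $F_2\times F_2$. The corresponding powers of twists in $B_p$ satisfy the same commutation relations and map onto this group, so they generate an isomorphic copy of it. Its free factors are permuted cyclically by $\theta$. Choose $A\cong F_2\times F_2$ inside the commutator subgroup of one factor, so that $A\leq\ker\pi$. The homomorphism that is $\theta^{-i}$ on the $i$-th translate of that factor restricts to the required $f$. \qed

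\medskip

All our constructions depend on a central direction, and we do not know whether $F_2\times F_2$ itself has an irrational growth series or an irrational translation number for some finite generating set. Nor do we know whether an automatic group can have irrational growth for \emph{every} finite generating set.

\begin{thebibliography}{99}

\bibitem{Benson} M.~Benson, \emph{Growth series of finite extensions of $\Z^n$ are rational}, Invent. Math. \textbf{73} (1983).

\bibitem{BDM} D.~Bessis, F.~Digne and J.~Michel, \emph{Springer theory in braid groups and the Birman--Ko--Lee monoid}, Pacific J. Math. \textbf{205} (2002).

\bibitem{Brooks} R.~Brooks, \emph{Some remarks on bounded cohomology}, in Riemann Surfaces and Related Topics, Ann. of Math. Stud. \textbf{97}, 1981.

\bibitem{Cannon} J.~W. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata \textbf{16} (1984).

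\bibitem{Charney} R.~Charney, \emph{Geodesic automation and growth functions for Artin groups of finite type}, Math. Ann. \textbf{301} (1995).

\bibitem{Chiswell} I.~M. Chiswell, \emph{The growth series of a graph product}, Bull. London Math. Soc. \textbf{26} (1994).

\bibitem{Conner} G.~R. Conner, \emph{A class of finitely generated groups with irrational translation numbers}, Arch. Math. \textbf{69} (1997).

\bibitem{Corson} J.~M. Corson, \emph{Extended finite automata and word problems}, Internat. J. Algebra Comput. \textbf{15} (2005).

\bibitem{DS} M.~Duchin and M.~Shapiro, \emph{The Heisenberg group is pan-rational}, Adv. Math. \textbf{346} (2019).

\bibitem{ECHLPT} D.~B.~A. Epstein, J.~W. Cannon, D.~F. Holt, S.~V.~F. Levy, M.~S. Paterson and W.~P. Thurston, \emph{Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{FLP} A.~Fathi, F.~Laudenbach and V.~Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque \textbf{66--67} (1979).

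\bibitem{GP} S.~Garrabrant and I.~Pak, \emph{Words in linear groups, random walks, automata and P-recursiveness}, J. Comb. Algebra \textbf{1} (2017).

\bibitem{GS} S.~M. Gersten and H.~B. Short, \emph{Rational subgroups of biautomatic groups}, Ann. of Math. \textbf{134} (1991).

\bibitem{GW} J.~Gonz\'alez-Meneses and B.~Wiest, \emph{On the structure of the centralizer of a braid}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004).

\bibitem{GH} R.~Grigorchuk and P.~de~la Harpe, \emph{On problems related to growth, entropy, and spectrum in group theory}, J. Dynam. Control Systems \textbf{3} (1997).

\bibitem{Gromov} M.~Gromov, \emph{Hyperbolic groups}, in Essays in Group Theory, MSRI Publ. \textbf{8}, 1987.

\bibitem{Kambites} M.~Kambites, \emph{Formal languages and groups as memory}, Comm. Algebra \textbf{37} (2009).

\bibitem{Kapovich} I.~Kapovich, \emph{Small cancellation groups and translation numbers}, Trans. Amer. Math. Soc. \textbf{349} (1997).

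\bibitem{Koberda} T.~Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{LL} E.-K. Lee and S.~J. Lee, \emph{Translation numbers in a Garside group are rational with uniformly bounded denominators}, J. Pure Appl. Algebra \textbf{211} (2007).

\bibitem{Mihailova} K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958).

\bibitem{RW} T.~R. Riley and A.~D. Warshall, \emph{The unbounded dead-end depth property is not a group invariant}, Internat. J. Algebra Comput. \textbf{16} (2006); arXiv:math/0504121.

\bibitem{Stanley} R.~P. Stanley, \emph{Enumerative Combinatorics}, Vol.~2, Cambridge University Press, 1999.

\bibitem{Stoll} M.~Stoll, \emph{Rational and transcendental growth series for the higher Heisenberg groups}, Invent. Math. \textbf{126} (1996).

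\bibitem{Swenson} E.~L. Swenson, \emph{Hyperbolic elements in negatively curved groups}, Geom. Dedicata \textbf{55} (1995).

\end{thebibliography}

\end{document}
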